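\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{condition}{Condition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TV}{\operatorname{TV}}

\title{Uniform risk bounds and credible bands\\ for Dirichlet process deconvolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We observe $n$ copies of $Y=X+\epsilon$, where the error has a known density whose Fourier transform decays like $|t|^{-w}$, $w>1$, and we put a fixed Dirichlet process prior on the law of $X$. The model is either periodic, or on the real line with Laplace-type errors, in which case our results are local. Assuming only that the density of $X$ is bounded above and below, we prove that the posterior contracts in sup-norm at the exact minimax rates: $(\log n/n)^{w/(2w+1)}$ for the density of $Y$ and $(\log n/n)^{1/(2w+1)}$ for the probabilities of intervals under the law of $X$. Thresholded posterior draws recover a H\"older density at the adaptive minimax sup-norm rate. We further prove a Bernstein--von Mises theorem that holds up to nearly the finest resolvable scale, and deduce that credible bands have asymptotically exact coverage. The method also gives the minimax sup-norm rate, up to logarithms, for Dirichlet mixtures of normal densities on the circle. It uses no tests: we show that posterior draws almost maximize the likelihood under local changes, and prove a regularity theorem for such almost maximizers.
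\end{abstract}

\section{Introduction}

Let $Y_1,\dots,Y_n$ be independent observations from the model
\begin{equation}\label{model}
Y=X+\epsilon,
\end{equation}
where $X$ has an unknown law $\mu_0$ and the independent error $\epsilon$ has a known density $\varphi$. Write $g_\mu=\varphi*\mu$, so that the law $P$ of $Y$ has density $g=g_{\mu_0}$. The classical Bayesian treatment of this problem gives $\mu$ a Dirichlet process prior $\Pi$ with base measure $\alpha$ (Ferguson \cite{Fe}, Lo \cite{Lo}). It requires no bandwidth, and its posterior is
\[
\Pi_n(d\mu)\propto e^{\ell_n(\mu)}\,\Pi(d\mu),\qquad \ell_n(\mu)=\sum_{i=1}^n\log g_\mu(Y_i).
\]

For estimators based on Fourier inversion, the local and uniform theory of \eqref{model} is well understood. Fan \cite{Fan} found the pointwise rates. Lounici and Nickl \cite{LN} found the minimax sup-norm rates, attained them adaptively by wavelet thresholding, and constructed conservative confidence bands; for other bands see Bissantz et al.\ \cite{BDHM} and Kato and Sasaki \cite{KS}. A motivation of \cite{LN} was that a small integrated error says little about the local behavior of a procedure.

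For the posterior $\Pi_n$ this concern has remained unanswered. The theory of Ghosal, Ghosh and van der Vaart \cite{GGV} gives Hellinger rates, from which $L^2$ and Wasserstein rates have been derived for $\Pi$ and related priors by Nguyen \cite{Ng}, Gao and van der Vaart \cite{GaV}, Donnet et al.\ \cite{DRRS} and Rousseau and Scricciolo \cite{RS}. For Laplace errors and compactly supported $\mu_0$, for example, \cite{GaV} gives the Hellinger rate $(\log n/n)^{3/8}$. In sup-norm, the testing approach of Gin\'e and Nickl \cite{GN} loses a power of $n$, and Hoffmann, Rousseau and Schmidt-Hieber \cite{HRS} explain the limits of arguments of that type. Optimal sup-norm rates and nonparametric Bernstein--von Mises theorems are known for priors built on wavelets, histograms or trees \cite{Ca,Ca2,CN,Na,NS}, and nearly parametric rates are known for normal mixtures at analytic densities \cite{Sc}. A Bernstein--von Mises theorem for a Euclidean parameter in certain mixtures is proved in \cite{FNV}. We know of no optimal sup-norm rate at finite smoothness for a Dirichlet process location mixture, and of no result on the coverage of its credible bands.

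In this article we prove both. Theorem \ref{main} states that a posterior draw estimates the $P$-probability of every interval $B$ to within a multiple of $\sqrt{|B|\log n/n}$, and gives the exact minimax sup-norm rates for $g$ and for $\mu_0$. For Laplace errors these are $(\log n/n)^{2/5}$ and $(\log n/n)^{1/5}$. Theorem \ref{thr} recovers the adaptive density rates of \cite{LN} from the posterior. Theorem \ref{bvm} is a Bernstein--von Mises theorem, and Corollary \ref{band} gives credible bands with exact asymptotic coverage. Theorem \ref{normal} treats direct density estimation by normal mixtures.

The difficulty is that the Dirichlet process has no independent coordinates at different resolutions, and becomes singular when shifted by a smooth function. It is, however, stable under two other operations: reweighting by a bounded function and adding an atom. Consequently no such change can increase the log-likelihood of a typical posterior draw by more than $C\log n$ (Lemma \ref{almost}). Applying this on windows of all sizes, we show that the gradient of the likelihood is the sum of a small regular term and a term that satisfies, approximately, Lindsay's \cite{Li} optimality conditions for a maximum likelihood estimator (Lemma \ref{decomp}). A local energy inequality then lets us halve the scale on which the draw is known to be accurate, until the noise level is reached. The strategy comes from the regularity theory of almost minimizers \cite{GG} and from local laws for Coulomb gases \cite{AS}.

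Our assumptions are stronger than those of \cite{LN}. We need a lower bound on the density of $X$ and regularity of the Fourier transform of $\varphi$. General errors are treated in the periodic model, the setting of \cite{JKPR}. On the real line we treat sums of signed exponential errors and obtain bounds on compact intervals, with no moment or support restriction on $X$.

\section{Main results}

The sample space is $\R$ or $\T=\R/\Z$. Arcs of $\T$ are called intervals, and $|B|$ is the length of $B$. Put $F[\varphi](t)=\int\varphi(x)e^{-itx}dx$, for $t\in\R$ or $t\in2\pi\Z$, respectively.

\begin{condition}\label{c1}
One of the following holds.
\begin{itemize}
\item[(P)] The sample space is $\T$, and $I=J=\T$. For some $w>1$ we have $F[\varphi]=1/m$, where $m:\R\to\mathbb C$ is smooth and
\begin{equation}\label{symbol}
|m(t)|\ge c(1+|t|)^w,\qquad |m^{(i)}(t)|\le C_i(1+|t|)^{w-i},\quad i\ge0 .
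\end{equation}
\item[(R)] The sample space is $\R$, $J$ is a compact interval, and $I$ is a nondegenerate compact interval in its interior. The error is $b_1E_1+\dots+b_wE_w$, with $w\ge2$, $b_k\neq0$ and independent standard exponential $E_k$.
\end{itemize}
\end{condition}

Case (P) includes wrapped Laplace errors and wrapped gamma errors of any shape $w>1$. Case (R) includes Laplace and Erlang errors; here \eqref{symbol} holds for $m(t)=\prod_k(1+ib_kt)$.

The base measure $\alpha$ is a fixed finite measure, of total mass $|\alpha|$, which dominates a positive multiple of Lebesgue measure on $J$.

\begin{condition}\label{c2}
The support of $\mu_0$ is contained in that of $\alpha$. On $J$, $\mu_0$ has a density $f$ with $1/D\le f\le D$.
\end{condition}

Except in Section \ref{secnormal}, we assume Condition \ref{c1} and let $\mu_0$ range over a tight family $\mathcal M$ of laws satisfying Condition \ref{c2}. Tightness is automatic in case (P). We write $P_n$ for the empirical measure and
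\[
h=h_n=\Bigl(\frac{\log n}{n}\Bigr)^{1/(2w+1)},\qquad \gamma_n=\sqrt{\frac{\log n}{n}}=h^{w+1/2}.
\]

\subsection{Minimax lower bounds}

We first record the benchmark. It is a routine variant of Theorem 1 in \cite{LN}. Suprema over $B$ always extend over intervals.

\begin{theorem}\label{lower}
Let $\mu_*$ satisfy Condition \ref{c2} with $D/2$ in place of $D$. Let $\mathcal M$ consist of the laws that satisfy Condition \ref{c2} and agree with $\mu_*$ outside $I$. Then, for some $c>0$ and all large $n$,
\[
\inf_{\tilde g}\sup_{\mathcal M}E\sup_{I}|\tilde g-g|\ge ch^w,\qquad
\inf_{\tilde\mu}\sup_{\mathcal M}E\sup_{B\subset I}|\tilde\mu(B)-\mu_0(B)|\ge ch,
\]
where the infima are over all estimators.
\end{theorem}

\subsection{Uniform fluctuations of the posterior}

\begin{theorem}\label{main}
There are constants $M=M(\varphi,\alpha,D,I,J)$ and $n_0$ with the following property. For $n\ge n_0$ and $\mu_0\in\mathcal M$, with probability at least $1-n^{-2}$, the posterior gives mass at least $1-n^{-2}$ to the set of $\mu$ such that
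\begin{align}
\Bigl|\int_B(g_\mu-g)\Bigr|&\le M\sqrt{\frac{|B|\log n}{n}}\quad\text{for every interval }B\subset I,\label{m1}\\
\sup_{I}|g_\mu-g|&\le M\Bigl(\frac{\log n}{n}\Bigr)^{w/(2w+1)},\label{m2}\\
\sup_{B\subset I}|\mu(B)-\mu_0(B)|&\le M\Bigl(\frac{\log n}{n}\Bigr)^{1/(2w+1)}.\label{m3}
\end{align}
\end{theorem}

By Theorem \ref{lower}, neither the powers nor the logarithms in \eqref{m2} and \eqref{m3} can be improved. Both losses are bounded and convex, so the posterior mean attains the two minimax risks up to constants.

\subsection{Optimal estimation over H\"older classes}

Posterior draws are discrete, so they have to be smoothed before they can be compared with $f$. Let $\phi,\psi$ generate a compactly supported orthonormal wavelet basis, periodized in case (P), of regularity $\bar s\ge w+4$. Let $I_0=\T$ in case (P), and let $I_0$ be a compact interval in the interior of $I$ in case (R). Fix a large $l_0$, so that all basis functions of level $l\ge l_0$ whose supports meet $I_0$ are supported in $I$. Put $\beta_{lk}(\mu)=\int\psi_{lk}\,d\mu$ and
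\[
K_j(\mu)(x)=\int K_j(x,y)\,d\mu(y),\qquad K_j(x,y)=\sum_k\phi_{jk}(x)\phi_{jk}(y).
\]
With the thresholds $\tau_l=\kappa2^{lw}\gamma_n$ of \cite{LN}, define
\[
f^T_\mu=K_{l_0}(\mu)+\sum_{l\ge l_0}\sum_k\beta_{lk}(\mu)1\{|\beta_{lk}(\mu)|>\tau_l\}\psi_{lk}.
\]
Let $\mathcal M(s,L)$ be the set of $\mu_0\in\mathcal M$ for which $f$ agrees on $J$ with a function of $B^s_{\infty\infty}$-norm at most $L$.

\begin{theorem}\label{thr}
Let $\kappa$ be large enough, depending on $M$, $\varphi$ and the basis. For every $0<s<\bar s$ and $L>0$ there is $C$ such that, for $n\ge n_0$,
\[
\sup_{\mathcal M(s,L)}E\,\Pi_n\Bigl\{\mu:\ \sup_{I_0}|f^T_\mu-f|>C\Bigl(\frac{\log n}{n}\Bigr)^{s/(2s+2w+1)}\Bigr\}\le 2n^{-2}.
\]
\end{theorem}

This is the minimax rate found in \cite{LN}. Neither the prior nor the thresholds depend on $s$ or $L$.

\subsection{Extensions and applications}\label{ext}

\subsubsection{A Bernstein--von Mises theorem}

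Let $\TV(a)$ be the total variation of a function $a$. Take functions $a_1,\dots,a_p$ that vanish outside $I$ and satisfy $\|a_i\|_\infty+\TV(a_i)\le B_n$. Both $p$ and the functions may depend on $n$. Put
\[
Z_i(\mu)=\sqrt n\Bigl(\int a_ig_\mu-P_na_i\Bigr),
\]
and let $\mathbb G$ be a centered normal vector with covariances $\Sigma_{ij}=\operatorname{Cov}_P(a_i,a_j)$.

\begin{theorem}\label{bvm}
For $n\ge n_0$ and $\mu_0\in\mathcal M$, the following holds with probability at least $1-n^{-2}$. If $\Phi\in C^2(\R^p)$ satisfies $\sum_i|\partial_i\Phi|\le\Phi_1$ and $\sum_{i,j}|\partial_{ij}\Phi|\le\Phi_2$, then
\begin{equation}\label{smooth}
\Bigl|\int\Phi(Z)\,d\Pi_n-E\Phi(\mathbb G)\Bigr|\le C\bigl(B_n\sqrt{h\log n}\,\Phi_1+B_n^2h\,\Phi_2\bigr).
\end{equation}
If moreover $\min_i\Sigma_{ii}\ge c>0$, then, with the supremum over all rectangles $\mathcal R\subset\R^p$,
\begin{equation}\label{rect}
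\sup_{\mathcal R}\bigl|\Pi_n(Z\in\mathcal R)-\Pr(\mathbb G\in\mathcal R)\bigr|\le C\bigl(B_n^2h\log^2(np)\bigr)^{1/4}.
\end{equation}
The constants depend only on $\varphi,\alpha,D,I,J$ and $c$.
\end{theorem}

Let $A$ be the Fourier multiplier with symbol $m$, so that $Ag_\mu=\mu$, and let $A^*$ be its adjoint. For a fixed smooth $\zeta$ supported in $I$, the choice $a=A^*\zeta$ shows that the posterior law of $\sqrt n(\int\zeta\,d\mu-P_nA^*\zeta)$ tends to $N(0,\operatorname{Var}_PA^*\zeta)$. No smoothness of $f$ is needed.

\subsubsection{Confidence bands}

Let $\bar f_n=\int K_j(\mu)\,d\Pi_n(\mu)$. Fix $\vartheta\in(0,1)$ and let $r_n$ be the posterior $\vartheta$-quantile of $\sup_{I_0}|K_j(\mu)-\bar f_n|$.

\begin{corollary}\label{band}
Let $0<s<\bar s$, and let $j=j_n$ satisfy $2^jh\log^2n\to0$ and $2^{j(2s+2w+1)}/(n\log n)\to\infty$. Then, uniformly over $\mathcal M(s,L)$,
\[
\Pr\bigl\{|f(x)-\bar f_n(x)|\le r_n\ \text{for all }x\in I_0\bigr\}\to\vartheta,\qquad r_n=O_P\bigl(2^{j(w+1/2)}\gamma_n\bigr).
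\]
\end{corollary}

For every such $s$ one can choose $j_n$ so that $r_n$ is within a logarithmic factor of the minimax rate. The second condition on $j_n$ is the usual undersmoothing requirement, so the band is not adaptive.

\subsubsection{Dirichlet mixtures of normal densities}\label{secnormal}

Now let $g$ be any density on $\T$, to be estimated from the sample $Y_1,\dots,Y_n$. Let $k_\sigma$ be the wrapped $N(0,\sigma^2)$ density, and let $\Pi_n^\sigma$ be the posterior in the model $k_\sigma*\mu$, $\mu\sim\Pi$, with $\alpha$ as in case (P).

\begin{theorem}\label{normal}
Suppose that $g\ge1/D$ and $\|g\|_{B^s_{\infty\infty}}\le L$ for some $s>0$. There is $C$ such that, for large $n$ and with probability at least $1-n^{-2}$,
\[
\Pi_n^\sigma\Bigl\{\mu:\ \|k_\sigma*\mu-g\|_\infty>(\log n)^C\bigl(\sigma^s+(n\sigma)^{-1/2}\bigr)\Bigr\}\le n^{-2}
\]
simultaneously for all $\sigma\in[(\log n)^C/n,(\log n)^{-C}]$.
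\end{theorem}

The bound can be integrated against the posterior of $\sigma$, for any prior on this range. If $\sigma\asymp n^{-1/(2s+1)}$, a scaling of the kind used by Ghosal and van der Vaart \cite{GV}, the rate is $n^{-s/(2s+1)}$ up to logarithms. The rate obtained from the general theory in \cite{GN} is $n^{-(s-1/2)/(2s+1)}$, again up to logarithms.

\section{Proofs}

Throughout, $n$ is large. Constants implied by $\lesssim$ do not depend on $n$, $\mu$ or $\mu_0$. A dyadic number is an integer power of $2$.

\subsection{Preliminaries}

Let $d=\lceil w\rceil+1$ and let $\mathcal P$ be the space of polynomials of degree less than $d$. Write $\|\nu\|$ for the total variation norm of a measure, and put $\|\zeta\|_{p,b}=\max_{i\le d}b^i\|\zeta^{(i)}\|_p$. Since $m(0)=1$, we have $A=1+\partial A_1$, where $A_1$ has a symbol of order $w-1$. In case (R), $A$ and $A_1$ are differential operators, so they act locally.

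Let $\Delta_j$, $j\ge0$, be a Littlewood--Paley decomposition, with $\Delta_j$ supported in $2^{j-1}\le|t|\le2^{j+1}$ for $j\ge1$. If a multiplier has a symbol of order $r$, the kernel of its product with $\Delta_j$ is bounded by
\begin{equation}\label{LP}
C_N2^{j(r+1)}(1+2^j|z|)^{-N}\quad\text{for every }N .
\end{equation}
This follows by integration by parts, and on $\T$ by Poisson summation. In particular $\varphi_j=\Delta_j\varphi$ satisfies $\|\varphi_j^{(i)}\|_1\lesssim2^{j(i-w)}$. Also, $\varphi$ is bounded and H\"older continuous of order $w_0=\min(w-1,1)/2$, and $\varphi'\in L^1$. Hence the $g_\mu$ are equicontinuous, with uniformly bounded sup-norms and variations. After shrinking $J$ slightly in case (R), we have $g\ge c>0$ on $J$.

\begin{lemma}\label{an}
Let $0<b\le1$.
\begin{itemize}
\item[(a)] $\|A\zeta\|_p\lesssim b^{-w}\|\zeta\|_{p,b}$ and $\|A_1\zeta\|_p\lesssim b^{1-w}\|\zeta\|_{p,b}$. For intervals $B\subset J$,
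\[
\Bigl|\int_BA\zeta\Bigr|\lesssim b^{-w}\min(|B|,b)\,\|\zeta\|_{\infty,b}.
\]
The same bounds hold for the adjoints.
\item[(b)] $\TV(\varphi*\nu)\lesssim b^{-1}\|\varphi*\nu\|_1+b^{w-1}\|\nu\|$ for every finite signed measure $\nu$. If $\nu$ is carried by an interval of length $b$ and annihilates $\mathcal P$, then
\[
\|\varphi*\nu\|_1\lesssim b^w\|\nu\|,\qquad\|\varphi*\nu\|_\infty+\TV(\varphi*\nu)\lesssim b^{w-1}\|\nu\|.
\]
\item[(c)] Let $a$ vanish outside an interval $J'$, and suppose that $|\nu(B)|\le\eta$ for all intervals $B\subset J'$ with $|B|\le b$. Then $|\int a\,d\nu|\lesssim\eta\,(b^{-1}\|a\|_1+\TV(a))$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), sum the bounds $\|A\Delta_j\zeta\|_p\lesssim2^{jw}\min(1,(2^jb)^{-d})\|\zeta\|_{p,b}$, and likewise for $A_1$. The integral bound follows from these and $A=1+\partial A_1$.

For the first part of (b), use Bernstein's inequality for $2^j\le1/b$ and $\|\varphi_j'\|_1\lesssim2^{j(1-w)}$ for the other $j$. For the second, Taylor's formula gives $\|\varphi_j*\nu\|_1\lesssim2^{-jw}\min(1,(2^jb)^d)\|\nu\|$.

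For (c), cut $J'$ into pieces of length of order $b$. On each piece the integral is at most $\eta(\sup|a|+\TV(a))$, and $\sup|a|$ is at most the mean of $|a|$ plus the variation of $a$.
\end{proof}

Put $\xi=P_n-P$. Let $\Omega_n$ be the event on which
\begin{equation}\label{noise}
|\xi(B)|\le C\bigl(\gamma_n\sqrt{|B|}+\gamma_n^2\bigr)\quad\text{for all intervals }B\subset J,
\end{equation}
on which $|\xi(B)|\le C\gamma_n$ for all intervals, and on which $\xi\{g<\eta\}\le\eta$ for one fixed $\eta$, chosen in Lemma \ref{cons}. Bernstein's inequality on a grid of mesh $1/n$ and the Dvoretzky--Kiefer--Wolfowitz and Hoeffding inequalities give $\Pr(\Omega_n)\ge1-n^{-2}$ for large $C$. All statements about the posterior below are made on $\Omega_n$.

For $\mu$ with positive likelihood define
\[
u=g_\mu-g,\qquad R(dy)=dy-\frac{P_n(dy)}{g_\mu(y)},\qquad S(x)=1-\int\frac{\varphi(y-x)}{g_\mu(y)}\,P_n(dy).
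\]
Then $S\le1$, $Au=\mu-\mu_0$, and
\begin{equation}\label{id}
g_\mu R=u\,dy-\xi,\qquad R(\varphi*\nu)=\int S\,d\nu .
\end{equation}
At a maximizer of the likelihood one would have $S\ge0$, with equality $\mu$-almost everywhere \cite{Li}.

\subsection{Proof of Theorem \ref{lower}}

Take a nonzero $\zeta\in C_c^\infty(0,1)$ orthogonal to $\mathcal P$, and $K\asymp1/h$ functions $\zeta_k=\zeta((\cdot-x_k)/h)$ with disjoint supports in $I$. By Lemma \ref{an}(a), the laws $\mu_k=\mu_*+ch^w(A\zeta_k)\,dy$ belong to $\mathcal M$ for small $c$. Since $g_{\mu_k}=g_{\mu_*}+ch^w\zeta_k$, these densities are separated by a multiple of $ch^w$. The Kullback--Leibler divergences of the samples from that under $\mu_*$ are $O(c^2nh^{2w+1})$, which is at most $(\log K)/16$ for small $c$.

If $\nu$ is the difference between $\mu_k$ and another of these laws, including $\mu_*$, then Lemma \ref{an}(b) gives
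\[
ch^{w+1}\|\zeta\|_2^2=\int\zeta_k\,(\varphi*\nu)\le\TV\bigl(\varphi(-\cdot)*\zeta_k\bigr)\sup_B|\nu(B)|\lesssim h^w\sup_{B\subset I}|\nu(B)|.
\]
Both claims now follow from Fano's method in the form of Theorem 2.5 in \cite{Ts}. \qed

\subsection{Posterior draws almost maximize the likelihood}

For a function $\lambda$ bounded away from $0$ and $\infty$, write $\mu^\lambda=\lambda\mu/\mu(\lambda)$.

\begin{lemma}\label{inv}
Let $\mu\sim\Pi$.
\begin{itemize}
\item[(a)] The law of $\mu^\lambda$ has $\Pi$-density $e^{-\alpha(\log\lambda)}\mu(1/\lambda)^{-|\alpha|}\le(\sup\lambda/\inf\lambda)^{|\alpha|}$.
\item[(b)] If $V\sim\operatorname{Beta}(1,|\alpha|)$, $X\sim\alpha/|\alpha|$ and $\mu$ are independent, then $(1-V)\mu+V\delta_X\sim\Pi$. We call this operation a birth.
\item[(c)] If a Markov kernel $\mathcal T$ satisfies $\Pi\mathcal T\le C\,\Pi$, then for every $t>0$,
\[
\Pi_n\Bigl\{\mu:\int e^{\ell_n(\mu')-\ell_n(\mu)}\,\mathcal T(\mu,d\mu')>Ct\Bigr\}\le1/t .
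\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) is the quasi-invariance of the gamma process \cite{TVY}. For simple $\lambda$ it is a change of variables in the Dirichlet distribution, and the general case follows by uniform approximation. Part (b) is Sethuraman's identity \cite{Se}. In (c), the posterior mean of the integral is at most $\int e^{\ell_n}d(\Pi\mathcal T)/\int e^{\ell_n}d\Pi\le C$, and Markov's inequality applies.
\end{proof}

\begin{lemma}\label{cons}
For every $\eta_0>0$ we have $\Pi_n(\|u\|_\infty>\eta_0)\le n^{-3}$ for large $n$.
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. The map $\mu\mapsto g_\mu$ is continuous from the weak topology to the sup-norm. So there is a law $Q_0$ with $N$ atoms in the support of $\alpha$ such that $\|g_{Q_0}-g\|_\infty<\eta^2/2$. By tightness of $\mathcal M$, it can be taken from a fixed finite list.

After $N$ births, $\mu$ becomes $\mu'=(1-t)\mu+tQ$, with $(t,Q)$ independent of $\mu$. With a probability bounded below independently of $n$, we have $|t-1/2|<\eta$ and $\|g_Q-g\|_\infty<\eta^2$. By Lemma \ref{inv}(c), for all $\mu$ outside a set of posterior mass $n^{-3}$, some such $\mu'$ satisfies
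\[
\eta\ge P_n\log(g_{\mu'}/g_\mu)\ge P_n(1-g_\mu/g_{\mu'}).
\]
The three functions $1-g_\mu/g_{\mu'}$, $-u/(g+g_\mu+\eta^2)$ and $-u/(g+g_\mu)$ are bounded by $2$ in absolute value, and they differ by $O(\eta)$ on $\{g\ge\eta\}$. The second has variation $O(\eta^{-2})$. The $P$-integral of the third equals $\frac12\int u^2/(g+g_\mu)\ge\|u\|_1^2/4$. Thus
\[
\|u\|_1^2\lesssim\eta+P(g<\eta)+\eta^{-2}\gamma_n .
\]
Tightness gives $P(g<\eta)\to0$ uniformly as $\eta\to0$. Equicontinuity turns a small $L^1$-norm into a small sup-norm.
\end{proof}

If $\|u\|_\infty$ is small enough, then
\begin{equation}\label{dom}
g_\mu\ge c\ \text{ on }J,\qquad\max_{i\le d}\sup_{x\in J}|\varphi^{(i)}(y-x)|\lesssim g_\mu(y)\ \text{ for }y\notin J .
\end{equation}
The second assertion concerns only case (R). There $p=\varphi(y-\cdot)$ is nonnegative and solves $A^*p=0$ on $J$. The solutions form a finite-dimensional space of analytic functions. For a fixed smooth cutoff $0\le\theta\le1$ supported in $J$, equivalence of norms gives
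\[
g_\mu(y)\ge\int\theta p\,d\mu_0+\int u\,A^*(\theta p)\ge(c-C\|u\|_\infty)\|p\|_{C^d(J)} .
\]

Let $\mathcal W$ be the family of half-open intervals in $J$ of length at most $1/2$ with endpoints in $2^{-\lfloor\log_2n\rfloor}\Z$.

\begin{lemma}\label{almost}
Let $\eta_0>0$ be small. There is a set $\mathcal G_n$ with $\Pi_n(\mathcal G_n)\ge1-n^{-2}$ whose elements satisfy $\|u\|_\infty\le\eta_0$ and have the following property. Let $W\in\mathcal W$, $p\in\mathcal P$ with $\sup_W|p|\le1/2$, $x\in J$ and $0\le t\le1/2$. If $\mu'$ is the normalization of $(1-p1_W)\mu+t\delta_x$, then
\begin{equation}\label{am}
n^{-1}\bigl(\ell_n(\mu')-\ell_n(\mu)\bigr)\le C\gamma_n^2 .
\end{equation}
The constant $C$ does not depend on $\eta_0$.
\end{lemma}

\begin{proof}
For each $W$ take a $1/n$-net, for the sup-norm on $W$, of the polynomials in question. For $\bar p$ in the net, let $\mathcal T$ reweight by $\bar\lambda=1-\bar p1_W$ and then perform a birth. There are $O(n^{d+2})$ such kernels, and each satisfies $\Pi\mathcal T\le3^{|\alpha|}\Pi$. Let $\mathcal G_n$ be the set where $\|u\|_\infty\le\eta_0$ and all the integrals in Lemma \ref{inv}(c) are at most $n^{d+6}$. It has the stated mass.

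Write $\mu'=(1-t')\mu^\lambda+t'\delta_x$ with $\lambda=1-p1_W$. Then $t'\le1/2$ and $g_{\mu'}\ge g_\mu/6$. Choose $\bar p$ within $1/n$ of $p$. With probability at least $cn^{-1-1/w_0}$, the birth has $V\in[t',t'+1/n]$, $X\in J$ and $|X-x|\le n^{-1/w_0}$. In that case \eqref{dom} gives $|\varphi(y-X)-\varphi(y-x)|\lesssim g_\mu(y)/n$ for all $y$. The resulting measure $\mu''$ therefore satisfies $g_{\mu''}\ge(1-C/n)g_{\mu'}$. Hence $cn^{-1-1/w_0}e^{\ell_n(\mu')-\ell_n(\mu)}\le n^{d+6}$, which proves \eqref{am}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Fix $\mu\in\mathcal G_n$. The rest of this proof is deterministic. Put
\[
I_r=\{y:\operatorname{dist}(y,I)\le\sqrt r\},
\]
so that $I_r=\T$ in case (P). We shall fix a large dyadic $C_0$ and then a small dyadic $r_0$ with $I_{r_0}\subset J$. For dyadic $\rho\in[h,r_0/8]$ consider the statement
\[
H(\rho):\qquad |u|\le r^w\ \text{ on }I_r,\ \text{ for every dyadic }r\in[\rho,r_0].
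\]
We show that $H(\rho)$ implies $H(\rho/2)$ as long as $\rho$ is small and $\rho/h$ is large. Write $I'=I_{3\rho/4}$.

\begin{lemma}\label{decomp}
Assume $H(\rho)$. On $I'$ we can write $S=\tilde S+T$, where $T=\sum_{1\le2^j\le1/\rho}T_j$ with smooth $T_j$, and
\begin{equation}\label{Tj}
|T_j^{(i)}|\lesssim\gamma_n2^{j(i+1/2-w)}\quad(i\le d),\qquad0\le\tilde S\le2 .
\end{equation}
Moreover, every interval $B\subset I'$ with $|B|\le\rho$ satisfies
\begin{equation}\label{slack}
\mu(B)\lesssim\rho,\qquad\int_B\tilde S\,d\mu\lesssim h^w\rho^{w+1}.
\end{equation}
\end{lemma}

\begin{proof}
Call $W\in\mathcal W$ admissible if it meets $I'$ and its length $b$ lies in $[C_0\rho,C_0r_0]$.

\emph{Step 1: $\mu$ is spread out on admissible intervals.} Take a dyadic $r$ with $r\le b/C_0<2r$. If $r_0$ is small, the concentric interval $3W$ lies in $I_r$. For $\zeta$ supported in $3W$, Lemma \ref{an}(a) gives
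\[
\Bigl|\int\zeta\,d(\mu-\mu_0)\Bigr|=\Bigl|\int u\,A^*\zeta\Bigr|\lesssim C_0^{-w}b\,\|\zeta\|_{\infty,b}.
\]
Apply this to a bump function equal to one on $W$, and to $p^2$ times a bump function inside $W$. For large $C_0$, Condition \ref{c2} yields
\begin{equation}\label{spread}
\mu(W)\lesssim b,\qquad\int_Wp^2\,d\mu\gtrsim b\sup_Wp^2\quad(p\in\mathcal P).
\end{equation}

\emph{Step 2: a one-sided bound.} Let $P_W$ be the orthogonal projection of $S$ on $\mathcal P$ in $L^2(\mu|_W)$. For $x\in W$, let $p_x\in\mathcal P$ represent evaluation at $x$ in this inner product. By \eqref{spread}, $\sup_W|p_x|\lesssim1/b$. The measure $\nu=\delta_x-p_x1_W\mu$ annihilates $\mathcal P$, has $\|\nu\|\lesssim1$, and satisfies $\int S\,d\nu=S(x)-P_W(x)$.

Put $z=(\varphi*\nu)/g_\mu$. Outside $J$, Taylor's formula and \eqref{dom} give $|z|\lesssim b^d$. On $J$ we use Lemma \ref{an}(b), and then Lemma \ref{an}(c) with the bound $P_n(B)\lesssim b$ for $|B|\le b$. This gives $|z|\lesssim b^{w-1}$ and $P_nz^2\lesssim b^{2w-1}$.

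Let $t=c\gamma_nb^{1/2-w}$, which is at most $cb$ because $b\ge h$. For small $c$, Lemma \ref{almost} applies to the probability measure $\mu+t\nu$, and $|tz|\le1/2$. Thus
\[
C\gamma_n^2\ge P_n\log(1+tz)\ge tP_nz-t^2P_nz^2\ge-t\int S\,d\nu-C\gamma_n^2 .
\]
Since $\int_W(S-P_W)\,d\mu=0$, we conclude that
\begin{equation}\label{oneside}
S-P_W\ge-C\gamma_nb^{w-1/2}\ \text{ on }W,\qquad\int_W|S-P_W|\,d\mu\lesssim\gamma_nb^{w+1/2}.
\end{equation}
If $W\subset W'$ are admissible and of comparable length, \eqref{spread} and \eqref{oneside} imply
\begin{equation}\label{comp}
\sup_W|P_W-P_{W'}|\lesssim b^{-1}\int_W|P_W-P_{W'}|\,d\mu\lesssim\gamma_nb^{w-1/2}.
\end{equation}
Next apply \eqref{am} with $t=0$ and $p=\gamma_nP_W/\sup_W|P_W|$, if $P_W\ne0$. Its left side is at least $\int_WSp\,d\mu-\gamma_n^2$. By \eqref{spread},
\begin{equation}\label{top}
\sup_W|P_W|\lesssim\gamma_n/b .
\end{equation}

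\emph{Step 3: gluing.} Let $2^{-j_0}=C_0r_0/8$ and $2^{-j_1}=C_0\rho$. Take a smooth $\theta\ge0$ supported in $(-1,1)$ with $\sum_k\theta(\cdot-k)=1$. For $j_0\le j\le j_1$ put $W_{jk}=2^{-j}[k-1,k+1)$ and, on $I'$,
\[
U_j=\sum_k\theta(2^j\cdot-k)P_{W_{jk}} .
\]
Let $T_{j_0}=U_{j_0}$ and $T_j=U_j-U_{j-1}$ for $j_0<j\le j_1$; the other $T_j$ are zero. All windows of levels $j-1$ and $j$ that contain a given point of $I'$ lie in one admissible interval $W'$ of length $6\cdot2^{-j}$. Subtracting $P_{W'}$ from both $U_j$ and $U_{j-1}$, we obtain the bound on $T_j^{(i)}$ from \eqref{comp} and Markov's inequality for polynomials. For $j=j_0$ it follows from \eqref{top}, since $r_0$ is fixed.

By \eqref{oneside}, $S-U_{j_1}\ge-C\gamma_n\rho^{w-1/2}$. Subtract the constant $C\gamma_n\rho^{w-1/2}$ from $T_{j_1}$. Then $\tilde S=S-T\ge0$, and $\tilde S\le1+O(\gamma_n)\le2$. Finally, \eqref{slack} follows from \eqref{spread}, \eqref{oneside} and $\gamma_n\rho^{w+1/2}\le h^w\rho^{w+1}$.
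\end{proof}

We also need that $u$ is regular at scale $\rho$. Under $H(\rho)$,
\begin{equation}\label{hold}
|u(y)-u(x)|\lesssim\rho^w(|y-x|/\rho)^{w_0},\qquad x\in I_{\rho/2},\ |y-x|\le\rho .
\end{equation}
In case (P), $\|\Delta_ju\|_\infty\lesssim\rho^w$ for all $j$. For $2^j\ge1/\rho$, \eqref{LP} and \eqref{slack} give $\|\Delta_ju\|_\infty=\|\varphi_j*(\mu-\mu_0)\|_\infty\lesssim2^{j(1-w)}\rho$. Summing with Bernstein's inequality proves \eqref{hold}. In case (R), on an interval $B\subset I'$ of length $\rho$ we have the elementary inequality
\[
\sup_B|u^{(i)}|\lesssim\rho^{-i}\sup_B|u|+\rho^{w-1-i}|u^{(w)}|(B),\qquad i<w .
\]
The measure $u^{(w)}$ is a multiple of $\mu-\mu_0$ plus derivatives of lower order, which can be absorbed because $r_0$ is small. Thus
\begin{equation}\label{der}
|u^{(i)}|\lesssim\rho^{w-i}\ \text{ on }I',\qquad i<w,
\end{equation}
and \eqref{hold} follows again.

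The next lemma constructs a change of $\mu$ that reduces the error $u$ near one point.

\begin{lemma}\label{test}
For every $\delta\in(0,1)$ there are $C_\delta$ and $\rho_\delta$ with the following property. Assume $H(\rho)$ with $\rho\le\rho_\delta$, and let $x\in I_{\rho/2}$. Then there exist a function $0\le\chi\le1$, a signed measure $\nu$ and a positive measure $\nu_1$ such that
\begin{itemize}
\item[(i)] $\chi$, $\nu$, $\nu_1$ and $\varphi*\nu$ are supported in the interior of $I'$;
\item[(ii)] $\chi\ge c$ on $[x-\rho,x+\rho]$, with $c>0$ independent of $\delta$, and $\sum_k\sup_{[k\rho,(k+1)\rho]}\chi\le C_\delta$;
\item[(iii)] $\nu\le\chi\mu-(2D)^{-1}\chi\,dy+\nu_1$, with $\|\nu_1\|\le\delta\rho^{2w+1}$ and $\|\nu\|\le C_\delta\rho$;
\item[(iv)] $\|\varphi*\nu-\chi u\|_1\le\delta\rho^{w+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $[A,\chi]u=A(\chi u)-\chi Au$.

\emph{Case (R).} Let $0\le\theta\le1$ be a smooth cutoff that equals one near $0$ and is supported in $[-0.1,0.1]$. With $N=2w+2$ and a large constant $K$, put
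\[
\chi(y)=\Bigl(1+\frac{(y-x)^2}{K^2\rho^2}\Bigr)^{-N}\theta\Bigl(\frac{y-x}{\sqrt\rho}\Bigr),\qquad\nu=A(\chi u)=\chi\mu-\chi f\,dy+[A,\chi]u\,dy .
\]
Then $\varphi*\nu=\chi u$, and (i), (ii) and (iv) hold. We have $|\chi^{(i)}|\le C(K\rho)^{-i}\chi+C_K\rho^{N-i}$. By Leibniz's rule and \eqref{der}, $|[A,\chi]u|\le C\chi/K+C_K\rho^N$. This proves (iii) for large $K$ and small $\rho$.

\emph{Case (P).} Take small dyadic numbers $\eta_1$ and $\eta_2\le\eta_1/100$. Put $b=2^{-j}=\eta_1\rho$ and $N=\eta_2/b$, which is an integer if $\rho$ is small. Let $\omega(y)=(1+N|y-x|)^{-2}$, and let $\chi$ be the convolution of $\omega$ with the Fej\'er kernel of degree $N$. Then $\chi\asymp\omega$, $|\chi'|\le2N\chi$ and $\|\chi'\|_1\lesssim1$, and (ii) holds.

Let $\bar u=\sum_{i\le j}\Delta_iu$, so that $\|\bar u\|_\infty\lesssim\rho^w$. Define $\nu_1=0$ and
\[
\nu=A(\chi\bar u)+\chi A(u-\bar u)=\chi\mu-\chi f\,dy+[A,\chi]\bar u\,dy .
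\]
On $\bar u$ and $\chi\bar u$, the operator $A$ agrees with $A\sum_{i\le j+2}\Delta_i$. By \eqref{LP} and $w>1$, the kernel of the latter is $O(b^{1-w}(b+|z|)^{-2})$. Splitting the integral at $|z|=1/N$, we get
\[
|[A,\chi]\bar u(y)|\lesssim\eta_1^{-w}\int\frac{b\,|\chi(y+z)-\chi(y)|}{(b+|z|)^2}\,dz\lesssim\eta_1^{-w}\eta_2\log(1/\eta_2)\,\chi(y).
\]
Together with \eqref{slack}, this gives (iii) if $\eta_2$ is small in terms of $\eta_1$.

For $i>j$ put $v_i=A\Delta_iu$ and $\tilde\varphi_i=\sum_{|l-i|\le3}\varphi_l$. Since $\chi$ is a trigonometric polynomial of degree at most $N$,
\[
\varphi*\nu-\chi u=\sum_{i>j}\bigl(\tilde\varphi_i*(\chi v_i)-\chi\,(\tilde\varphi_i*v_i)\bigr).
\]
The $i$th term has $L^1$-norm at most $\|\chi'\|_1\|v_i\|_\infty\int|z\tilde\varphi_i(z)|\,dz\lesssim2^{-i}\rho^w$. The sum is $O(\eta_1\rho^{w+1})$, which proves (iv) for small $\eta_1$.
\end{proof}

\paragraph{The energy inequality.} Let $a=\varphi*\nu$, with $\nu$ from Lemma \ref{test}. Then $\|a\|_1\le C_\delta\rho^{w+1}$, and $\TV(a)\le C_\delta\rho^w$ by Lemma \ref{an}(b). The function $1/g_\mu$ has bounded variation on $J$. So \eqref{noise} shows that the measure $\xi/g_\mu$ gives mass $O(h^{w+1})$ to intervals in $J$ of length at most $h$. The first identity in \eqref{id} and Lemma \ref{an}(c) give
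\[
R(a)=\int\frac{au}{g_\mu}-\int\frac{a}{g_\mu}\,d\xi\ge c\int\chi u^2-C\delta\rho^{2w+1}-C_\delta h^w\rho^{w+1}.
\]
By \eqref{Tj} and Lemma \ref{an}(a), $|A^*T|\lesssim\gamma_n\rho^{-1/2}\le h^w$. The second identity in \eqref{id}, together with \eqref{slack} and $0\le\tilde S\le2$, gives
\[
R(a)=\int\tilde S\,d\nu+\int a\,A^*T\le-\frac1{2D}\int\chi\tilde S+2\delta\rho^{2w+1}+C_\delta h^w\rho^{w+1}.
\]
Therefore, with $C$ independent of $\delta$,
\begin{equation}\label{energy}
\int_{x-\rho}^{x+\rho}(u^2+\tilde S)\le\bigl(C\delta+C_\delta(h/\rho)^w\bigr)\rho^{2w+1},\qquad x\in I_{\rho/2}.
\end{equation}

\paragraph{Iteration.} If $|u(x)|>(\rho/2)^w$, then by \eqref{hold} the left side of \eqref{energy} is at least $c_1\rho^{2w+1}$, with $c_1>0$ independent of $\delta$. Fix $\delta$ with $C\delta<c_1/2$, and then $C_1\ge2$ with $C_\delta C_1^{-w}<c_1/2$. It follows that $H(\rho)$ implies $H(\rho/2)$ whenever $C_1h\le\rho\le\rho_\delta$.

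Fix a dyadic $\rho_0\le\min(\rho_\delta,r_0/8)$ and take $\eta_0\le\rho_0^w$ in Lemma \ref{almost}. Then $H(\rho_0)$ holds. By induction, $H(\rho)$ holds for a deterministic dyadic $\rho\in[h,C_1h)$. From now on $\rho$ has this value. This proves \eqref{m2}. By \eqref{id}, \eqref{slack} and \eqref{energy} we also obtain
\begin{equation}\label{final}
|R(B)|\lesssim h^{w+1},\qquad\int_B\tilde S\,(d\mu+dy)\lesssim h^{2w+1},\qquad B\subset I_{\rho/2},\ |B|\le h .
\end{equation}

\paragraph{Conclusion.} Let $\zeta_h$ be an even smooth mollifier at scale $h$, supported in $[-h,h]$, and let $B\subset I$. Since $\mu$ and $\mu_0$ give mass $O(h)$ to intervals of length $h$ near $I$,
\[
(\mu-\mu_0)(B)=\int_BA(u*\zeta_h)+O(h)=O(h)
\]
by Lemma \ref{an}(a). This is \eqref{m3}.

For $|B|\le h$, \eqref{m1} follows from \eqref{m2}. For $|B|>h$, \eqref{final} and Lemma \ref{an}(c) give
\[
R(B)=R(1_B*\zeta_h)+O(h^{w+1})=\int_BA^*(S*\zeta_h)+O(h^{w+1}).
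\]
On $I$, the function $T_j*\zeta_h$ has $\|\cdot\|_{\infty,b}$-norm $O(\gamma_nb^{w-1/2})$ with $b=2^{-j}$. By \eqref{final}, the same holds for $\tilde S*\zeta_h$ with $b=\rho$. Hence Lemma \ref{an}(a) yields
\[
|R(B)|\lesssim\gamma_n\sum_{b\text{ dyadic}}\min(|B|b^{-1/2},b^{1/2})+\gamma_n\sqrt h\lesssim\gamma_n\sqrt{|B|}.
\]
Since $u\,dy=g_\mu R+\xi$ and $g_\mu$ has bounded variation, \eqref{m1} follows. \qed

\subsection{Proof of Theorem \ref{thr}}

Apply Lemma \ref{an}(a) and (c) with $b=2^{-l}$. If $\mu$ satisfies \eqref{m1}, then
\[
|\beta_{lk}(\mu)-\beta_{lk}(\mu_0)|=\Bigl|\int u\,A^*\psi_{lk}\Bigr|\le CM2^{lw}\gamma_n
\]
for all wavelets supported in $I$. The scaling coefficients obey the same bound and contribute $O(\gamma_n)$. If $\kappa\ge2CM$, each thresholded coefficient differs from $\beta_{lk}(\mu_0)$ by at most $\min(|\beta_{lk}(\mu_0)|,2\tau_l)$. Thus
\[
\sup_{I_0}|f^T_\mu-f|\lesssim\gamma_n+\sum_l\min\bigl(2^{-ls},2^{l(w+1/2)}\gamma_n\bigr)\lesssim\gamma_n^{2s/(2s+2w+1)} .
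\]
This proves the theorem. \qed

\subsection{Proofs for Section \ref{ext}}

\begin{proof}[Proof of Theorem \ref{bvm}]
A usual route to such results is a change of variables in the prior \cite{CN,CR}. We use its infinitesimal form, in directions that depend on $\mu$, and then a Gaussian comparison based on Stein kernels as in \cite{FK}. Write $E_n$ for posterior expectation.

\emph{Step 1: integration by parts.} For a bounded function $e$, let $\partial_eF(\mu)$ be the derivative of $F(\mu^{\exp(te)})$ at $t=0$. Then $\partial_e\mu(a)=\mu(ae)-\mu(a)\mu(e)$ and $\partial_e\ell_n=-n\int Se\,d\mu$, where $|\int Se\,d\mu|\le2\|e\|_\infty$. Let $F$ be a $C^1$ function of finitely many integrals of bounded functions. Integrate $Fe^{\ell_n}$ against the law in Lemma \ref{inv}(a), with $\lambda=\exp(te)$, and differentiate at $t=0$. This gives
\begin{equation}\label{ibp}
E_n\Bigl[F\,n\int Se\,d\mu\Bigr]=E_n\bigl[\partial_eF+F\,(\alpha(e)-|\alpha|\mu(e))\bigr].
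\end{equation}

\emph{Step 2: the directions.} Put $q_i=A((a_ig)*\zeta_h)$ and $b=C_0\rho\asymp h$. Let $W$ range over the cells $[kb,(k+1)b)$ within distance $h$ of $I$. They are admissible, lie in $I_{\rho/2}$ and cover the supports of the $q_i$. Using $A=1+A_1\partial$ and Lemma \ref{an}(a),
\begin{equation}\label{qi}
\sum_W\sup_W|q_i|\lesssim h^{-1}\|q_i\|_1+\|q_i'\|_1\lesssim h^{-w}B_n .
\end{equation}
For $W=[kb,(k+1)b)$, let $e_W$ be the column vector of the functions $e_{Wr}(x)=(x/b-k)^r1_W(x)$, $0\le r<d$. Put $\Gamma_W=b^{-1}\int e_We_W^\top d\mu$. By \eqref{spread}, on $\mathcal G_n$ these matrices lie in a fixed compact set of positive definite matrices. Fix a smooth, compactly supported matrix function $\Psi$ that equals the inverse on that set. For every $\mu$ define
\[
v_{iW}(\mu)=\Psi(\Gamma_W)\,b^{-1}\int e_Wq_i,\qquad c_i=\sum_Wv_{iW}^\top e_W .
\]
On the support of $\Psi$ we have $\mu(W)\lesssim b$, so $\partial_{e_{Wr}}\Gamma_W$ is bounded there. Hence, for every $\mu$,
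\begin{equation}\label{vi}
|v_{iWr}|+|\partial_{e_{Wr}}v_{iWr}|\lesssim\sup_W|q_i| .
\end{equation}

Now let $\mu\in\mathcal G_n$. Then $c_i\mu-q_i\,dy$ annihilates $\mathcal P$ on each cell. By \eqref{Tj}, $T$ is within $O(h^{2w})$ of its Taylor polynomial of degree $d-1$ on each cell. Together with \eqref{final}, \eqref{qi} and \eqref{vi}, this gives
\[
\int Sc_i\,d\mu=\int Sq_i+O(h^{w+1}B_n)=R\bigl((a_ig)*\zeta_h\bigr)+O(h^{w+1}B_n).
\]
The function $(a_ig)*\zeta_h-a_ig_\mu$ has $L^1$-norm $O(hB_n)$ and variation $O(B_n)$. Since $Z_i=\sqrt n\,R(a_ig_\mu)$, \eqref{final} and Lemma \ref{an}(c) show that
\begin{equation}\label{drift}
Z_i=\sqrt n\int Sc_i\,d\mu+O\bigl(B_n\sqrt{h\log n}\bigr).
\end{equation}
Lemma \ref{an}(b), applied cell by cell, also gives $\|\varphi*(c_i\mu)-a_ig\|_1\lesssim hB_n$. Therefore
\begin{equation}\label{kern}
\tau_{ij}:=\int a_j\,\varphi*(c_i\mu)-\mu(c_i)\int a_jg_\mu=\Sigma_{ij}+O(hB_n^2).
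\end{equation}
Outside $\mathcal G_n$ we still have $\|c_i\|_\infty\lesssim\sqrt nB_n$. There the errors in \eqref{drift} and \eqref{kern} are $O(nB_n)$ and $O(\sqrt nB_n^2)$, and this set has posterior mass at most $n^{-2}$.

\emph{Step 3: comparison.} Apply \eqref{ibp} to $v_{iWr}F(Z)$ with $e=e_{Wr}$, sum over $W$ and $r$, and divide by $\sqrt n$. We obtain
\[
E_n[Z_iF(Z)]=E_n\Bigl[\sum_j\tau_{ij}\partial_jF(Z)+\varrho_iF(Z)\Bigr],
\]
with $\varrho_i$ independent of $F$. By \eqref{qi}--\eqref{kern} and $h^{-w}n^{-1/2}\le\sqrt h$,
\[
E_n\max_i|\varrho_i|\lesssim B_n\sqrt{h\log n},\qquad E_n\max_{i,j}|\tau_{ij}-\Sigma_{ij}|\lesssim hB_n^2 .
\]
Take $\mathbb G$ independent of $Z$ and put $Z^t=\sqrt tZ+\sqrt{1-t}\,\mathbb G$. The last identity and Gaussian integration by parts give
\[
\frac d{dt}E\Phi(Z^t)=\frac12\sum_{i,j}E\bigl[(\tau_{ij}-\Sigma_{ij})\partial_{ij}\Phi(Z^t)\bigr]+\frac1{2\sqrt t}\sum_iE\bigl[\varrho_i\,\partial_i\Phi(Z^t)\bigr].
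\]
Integration over $t\in(0,1)$ proves \eqref{smooth}.

For \eqref{rect}, add the functions $-a_i$ to the family, so that only sets $\{z\le y\}$ need be considered. Let $\theta$ be a smooth step function and take
\[
\Phi(z)=\theta\Bigl((\eta\beta)^{-1}\log\sum_ie^{\beta(z_i-y_i)}\Bigr),\qquad\beta=\log(2p)/\eta .
\]
This lies between the indicators of $\{z\le y-C\eta\}$ and $\{z\le y+C\eta\}$, and has $\Phi_1\lesssim1/\eta$ and $\Phi_2\lesssim\log(2p)/\eta^2$. Nazarov's inequality (Lemma A.1 in \cite{CCK}) states that, if the variances are bounded below,
\begin{equation}\label{naz}
\Pr(\mathbb G\le y+\eta)-\Pr(\mathbb G\le y)\lesssim\eta\sqrt{\log(2p)} .
\end{equation}
The choice $\eta=(B_n^2h)^{1/4}$ gives \eqref{rect}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{band}]
For $x\in I_0$ put $a_x=2^{-j(w+1/2)}A^*K_j(x,\cdot)$. Then $2^{j(w+1/2)}\int a_xg_\mu=K_j(\mu)(x)$, while $f_n(x)=2^{j(w+1/2)}P_na_x$ is the linear wavelet deconvolution estimator. Lemma \ref{an}(a) gives
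\[
\|a_x\|_\infty+\TV(a_x)\lesssim2^{j/2},\qquad\|a_x\|_1\lesssim2^{-j/2},\qquad\|a_x\|_2\lesssim1 .
\]
The function $K_j(x,\cdot)$ has integral one, bounded $L^1$-norm and a support of length $O(2^{-j})$. So its squared $L^2$-norm is at least $c2^j$, and at least half of it comes from frequencies $|t|\ge c'2^j$. By \eqref{symbol}, $\|a_x\|_2\gtrsim1$, and hence $\operatorname{Var}_Pa_x\asymp1$.

Normalize all suprema by the factor $\sqrt n\,2^{-j(w+1/2)}$. Each of the following operations changes them by $o((\log n)^{-1/2})$:
\begin{itemize}
\item restricting $x$ to a grid of mesh $n^{-2}$, since $\|a_x-a_{x'}\|_\infty\lesssim2^{3j/2}|x-x'|$;
\item replacing $\bar f_n$ by $f_n$, by \eqref{smooth} with linear $\Phi$;
\item replacing $f$ by $K_j(\mu_0)$, since the bias is $O(2^{-js})$.
\end{itemize}
By \eqref{naz}, such changes are negligible. Let $\Psi_n$ be the distribution function of the maximum of $|\mathbb G_x|$ over the grid. By \eqref{rect}, the posterior distribution function of the normalized $\sup|K_j(\mu)-\bar f_n|$ is uniformly within $o(1)$ of $\Psi_n$ on $\Omega_n$.

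The same holds for the sampling distribution function of the normalized $\sup|\bar f_n-f|$. Indeed, for i.i.d.\ vectors with coordinates bounded by $B_n\ge1$ and variances of order one, Proposition 2.1 in \cite{CCK} bounds the error of the normal approximation over rectangles by $C(B_n^2\log^7(np)/n)^{1/6}$. Here $B_n^2\lesssim2^j\le n^{1/3}$.

On $\Omega_n$, the normalized $r_n$ thus lies between the deterministic quantiles of $\Psi_n$ of levels $\vartheta\pm o(1)$. These are $O(\sqrt{\log n})$, and both claims follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{normal}]
Write $g_\mu=k_\sigma*\mu$, $\Lambda=\log n$ and $\omega=\Lambda/\sigma$. The notation $a\preceq b$ means $a\le\Lambda^{C'}b$ for a fixed $C'$, and \emph{negligible} means $O(n^{-r})$ in sup-norm for every $r$. We work on the event \eqref{noise}, which does not involve $\sigma$.

\emph{Step 1: reduction to trigonometric polynomials.} Let $g_0=\sum_{2^j\le1/\sigma}\Delta_jg$, and define $f_0$ by $k_\sigma*f_0=g_0$. Then $\|g-g_0\|_\infty\lesssim\sigma^s$ and
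\[
\|f_0-g_0\|_\infty\lesssim\sum_{2^j\le1/\sigma}(\sigma2^j)^22^{-js}=o(1).
\]
So $f_0$ and $g_0$ lie in $[1/(2D),C]$. Put $u=g_\mu-g_0$, $U=\|u\|_\infty$ and $H=1+U\lesssim1/\sigma$. We may assume that $U\ge1/n$.

Intervals of length $\sigma$ have $\mu$-mass $O(\sigma H)$. Hence $v=\sum_{2^j\le\omega}\Delta_j(\mu-f_0)$ satisfies $\|v\|_\infty\lesssim\Lambda H$. The function $u-k_\sigma*v$ and its derivative are negligible, so $\|u'\|_\infty\lesssim\omega U$ by Bernstein's inequality. Thus there is $x\in n^{-2}\Z$ with $|u|\ge U/2$ on $[x-c/\omega,x+c/\omega]$.

\emph{Step 2: a local competitor.} Fix a function $\chi_0\asymp e^{-\sqrt{|y|}}$ on $\R$ with spectrum in $[-1,1]$ and $|\chi_0^{(r)}|\le C^r\chi_0$ for all $r$. To obtain one, convolve $e^{-\sqrt{|y|}}$ with a nonnegative kernel of that spectrum which is $O(e^{-|y|^{2/3}})$; such kernels come from Gevrey cutoff functions. Differentiation then acts as convolution with a kernel of the same decay, which gives the derivative bounds.

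Let $N=\lfloor(\sigma H\Lambda^3)^{-1}\rfloor$. Put $\chi=1$ if $N=0$, and otherwise
\[
\chi(y)=c\sum_{k\in\Z}\chi_0(N(y-x+k)),
\]
with $c$ fixed so that $\chi\le1$. Then $\int\chi\preceq\sigma H$, and $\chi\gtrsim1$ on $[x-c/\omega,x+c/\omega]$. Comparing Fourier coefficients, we find
\[
\chi\cdot(k_\sigma*v)=k_\sigma*\sum_{r,r'\ge0}\frac{(-\sigma^2)^{r+r'}}{2^{r'}r!\,r'!}\,\chi^{(r+2r')}v^{(r)} .
\]
By Bernstein's inequality, the terms other than $\chi v$ sum to $O(\sigma^2N\omega\|v\|_\infty\chi)=O(\chi/\Lambda)$. The measure $\chi(\mu-f_0-v)$ has spectrum in $|t|\ge\omega/4$, so its convolution with $k_\sigma$ is negligible. Up to a negligible function, therefore,
\[
\chi u=k_\sigma*(\chi\mu-q\,dy),\qquad q=\chi f_0+O(\chi/\Lambda)\ge0 .
\]
If $N\ge1$, discard $q$ where $|y-x|>\Lambda^4/N$. In either case, what remains is covered by $\preceq H$ intervals of length at most $\sigma$. On each of them, Carath\'eodory's theorem replaces $q\,dy$ by $O(\Lambda^2)$ positive atoms with the same moments up to degree $\Lambda^2$. Since $\|k_\sigma^{(r)}\|_\infty\le C^r\sqrt{r!}\,\sigma^{-r-1}$, the effect on $k_\sigma*q$ is negligible.

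We obtain a positive measure $Q$ of bounded mass with $K\preceq H$ atoms such that
\[
k_\sigma*\bigl((1-\chi/2)\mu+Q/2\bigr)=(1-\chi)g_\mu+\chi\,\frac{g_\mu+g_0}2
\]
up to a negligible function. Let $\mu'$ be the normalization of the measure on the left.

\emph{Step 3: almost maximality.} Apply Lemma \ref{inv}(c) to a single birth, and to all kernels that reweight by one of the possible functions $1-\chi/2$ and then perform $K\le n^2$ births. There are polynomially many of these. So outside a set of posterior mass $n^{-2}$, all the integrals in that lemma are at most $n^{C_2}$.

With probability at least $cn^{-2}$, a single birth has $V\in[1/n,2/n]$ and $|X-Y_i|\le\sigma$. It then multiplies the likelihood by at least $c/(ng_\mu(Y_i))$. Hence $\min_ig_\mu(Y_i)\ge n^{-C_2-4}$, and negligible errors have a negligible effect on the likelihood.

The measure $\mu'$ arises from $\mu^{1-\chi/2}$ by $K$ births whose weights are bounded away from one. Matching their weights and locations to within $n^{-C_3}$ has probability at least $n^{-C_4K}$. For large $C_3$ it changes the log-likelihood by $O(1)$. Thus
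\[
\ell_n(\mu')-\ell_n(\mu)\lesssim K\Lambda\preceq H .
\]

\emph{Step 4: the gain in likelihood.} Let $z=-u/(g_0+g_\mu)$. Concavity of the logarithm and $1-1/t\le\log t\le t-1$ give, up to a negligible term,
\[
\frac{\ell_n(\mu')-\ell_n(\mu)}n\ge P_n(\chi z)+\frac12\int\chi u=\frac12\int\frac{\chi u^2}{g_0+g_\mu}+\int\chi z\,(g-g_0)+\xi(\chi z).
\]
We have $|z|\lesssim U/H$ and $|z'|\lesssim\omega U/H$. For $U\le1$ the latter follows from $|u'|\lesssim\omega U$. For $U>1$ it follows from $|g_0'|\lesssim\omega$ and $|g_\mu'|\lesssim\omega g_\mu+1$.

Consequently $\|\chi z\|_1\preceq\sigma U$ and $\TV(\chi z)\preceq U$. By \eqref{noise} and Lemma \ref{an}(c), $|\xi(\chi z)|\preceq U\sqrt{\sigma/n}$. By the choice of $x$, the first term on the right is at least $cU^2/(\omega H)$. With $r=\sigma^s+(n\sigma)^{-1/2}$, Step 3 now gives
\[
(U/H)^2\preceq r\,U/H+r^2,
\]
and so $U/(1+U)\preceq r$. If $C$ is large enough in the stated range of $\sigma$, this forces $U\le1$. Then $U\preceq r$, and the theorem follows.
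\end{proof}

\end{document}
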